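\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate,1]{leftmargin=*,label=(\roman*)}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cp}[1]{\mathbb{CP}^{#1}}
\newcommand{\calR}{\mathcal R_{\Ric>0}}
\newcommand{\frg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Positive Ricci curvature on $6$-manifolds]{Positive Ricci curvature on simply connected $6$-manifolds via prescribed characteristic numbers}
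\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Positive Ricci curvature, $6$-manifolds, circle actions, characteristic numbers, surgery theory.}

\begin{abstract}
We show that every closed, simply connected smooth $6$-manifold admits a metric of positive Ricci curvature. Each such manifold is obtained by gluing two Ricci positive pieces with convex boundary along a diffeomorphism that preserves the isotopy class of the boundary metric. We construct enough of these diffeomorphisms to prescribe first the homology and then the characteristic numbers of the result, which is identified by surgery theory.

The main geometric ingredient is a theorem that lifts positive Ricci curvature along semi-free circle actions with fixed point set of codimension four.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a closed, simply connected smooth manifold of dimension $6$. By the work of Gromov--Lawson \cite{GL}, it carries a metric of positive scalar curvature. Whether it always carries a metric of positive Ricci curvature is a well-known open problem, see \cite{Rei2}. Our main result answers it.

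\begin{bigthm}\label{thm:main}
Every closed, simply connected smooth $6$-manifold admits a Riemannian metric of positive Ricci curvature.
\end{bigthm}

\begin{rem}
\begin{enumerate}
\item Earlier examples include Fano threefolds, linear sphere bundles over Ricci positive manifolds, connected sums of products of spheres \cite{SY} and manifolds with an effective $T^4$-action \cite{CG}. The most general results we know of are due to Reiser, who treated infinite families of boundaries of plumbings \cite{Rei1,Rei2} and of twisted suspensions \cite{Rei3}.
\item Theorem \ref{thm:main} makes no assumption on $w_2$, on torsion in homology or on the cup product. It applies for example to all homotopy $\cp3$'s and to all simply connected projective threefolds, including those that are Calabi--Yau or of general type.
\end{enumerate}
\end{rem}

\noindent A principal torus bundle over a closed Ricci positive manifold has an invariant Ricci positive metric if its total space has finite fundamental group \cite{GPT}. This gives the following consequence.

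\begin{bigcor}
A closed, simply connected $(n+6)$-manifold with a free $T^n$-action admits an invariant metric of positive Ricci curvature.
\end{bigcor}

\subsection{Circle actions with fixed points}
If a circle acts semi-freely with fixed point set of codimension $4$, then the orbit space is a smooth manifold, see Section \ref{sec:hopf} or \cite{HKS}.

\begin{bigthm}\label{thm:lift}
Let $S^1$ act semi-freely on a closed connected manifold $Y$ with non-empty fixed point set of codimension $4$. If $Y/S^1$ admits positive Ricci curvature, then $Y$ admits an invariant metric of positive Ricci curvature. The same holds for the blow-up of $Y$ along any union of fixed components.
\end{bigthm}

\noindent The metric is obtained by shrinking the orbits and gluing in Ricci flat $4$-manifolds along the fixed point set. This use of gravitational instantons goes back to Anderson \cite{And}. The closest earlier construction is that of Bru\`e--Naber--Semola \cite{BNS}, who obtain Ricci positive $4$-manifolds from a Gibbons--Hawking ansatz over a compact $3$-dimensional base. The lifting theorem of Searle--Wilhelm \cite{SW} requires principal orbits with finite fundamental group and does not apply here.

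\subsection{Outline of the argument}
The last step of our argument resembles an idea of Frenck \cite{Fre}, which builds on \cite{KKRW}. The characteristic numbers of a bundle over a sphere are additive in the clutching function. They can therefore be prescribed by constructing a few bundles with simple numbers and solving linear equations. Frenck uses this to find families of diffeomorphisms that act non-trivially on spaces of positively curved metrics. We work with single diffeomorphisms, that is with bundles over $S^1$, and with the opposite aim: we prescribe characteristic numbers inside the \emph{stabilizer} of a path component of the space of Ricci positive metrics. Block bundles, which supply the diffeomorphisms in \cite{Fre}, give no control on metrics; ours come from circle actions.

We construct a $5$-manifold $Y$ with two commuting circle actions. Each of them yields a path component of Ricci positive metrics by Theorem \ref{thm:lift}, and this component does not change when the image of the fixed point set is moved around in the orbit space. The crucial point is that the two components agree (Proposition \ref{prop:exchange}). Their stabilizer $\Gamma$ therefore contains the motions for both actions, and a product of such motions need not respect either action. We glue two fillings of $Y$ by elements of $\Gamma$. The action of $\Gamma$ on $H_2(Y)$ lets us prescribe the homology and $w_2$ of the result. Elements that act trivially on $H_2(Y)$ then let us prescribe its bordism class, which determines the diffeomorphism type.

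\section{Preliminaries}

\noindent Homology has integer coefficients and $\Delta=\operatorname{div}\operatorname{grad}$. The letter $c$ in an estimate denotes a positive constant. We write $\calR(Y)$ for the space of Ricci positive metrics on a closed manifold $Y$. The sign of the second fundamental form $\mathrm{II}$ of a boundary is such that $\mathrm{II}>0$ for a Euclidean ball.

\subsection{Gluing}

\begin{thm}[Perelman \cite{Per}, see also \cite{BWW}]\label{thm:perelman}
Let two compact Ricci positive manifolds be glued along an isometry of boundary components for which $\mathrm{II}_1+\mathrm{II}_2>0$. Then the metric can be smoothed in an arbitrarily small neighbourhood of the gluing locus so that it has positive Ricci curvature.
\end{thm}

\noindent The next two lemmas are versions of the neck construction of Perelman and Burdick \cite{Per,Bur}.

\begin{lem}\label{lem:neck}
Let $(h_s)_{s\in[0,1]}$ be a smooth path in $\calR(Y)$ that is constant near its ends. If $\tau>0$ is small and $t_0$ is large, then $dt^2+t\,h_{\tau\log(t/t_0)}$ has positive Ricci curvature on $[t_0,t_0e^{1/\tau}]\times Y$. The constants can be chosen uniformly for compact families of paths.
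\end{lem}

\begin{proof}
The slices have shape operator $(1+O(\tau))/2t$, whose $t$-derivative is $-(1+O(\tau))/2t^2$. Hence $\Ric(\partial_t,\partial_t)=(\frac14\dim Y+O(\tau))t^{-2}$. By the Gauss and Codazzi equations, $\Ric\ge ct^{-1}-O(t^{-2})$ on unit vectors tangent to $Y$, and the mixed terms are $O(\tau t^{-3/2})$.
\end{proof}

\begin{dfn}
Let $\frg$ be a path component of $\calR(Y)$. A compact manifold $X$ with $\partial X=Y$ is a \emph{convex filling of $\frg$} if it has a Ricci positive metric with $\mathrm{II}>0$ whose boundary metric lies in $\frg$.
\end{dfn}

\begin{lem}\label{lem:glue}
For a convex filling $X$ of $\frg$, every element of $\frg$ occurs as such a boundary metric. If $X'$ is a second convex filling of $\frg$, then $X\cup_YX'$ admits positive Ricci curvature.
\end{lem}

\begin{proof}
After multiplying the metric of $X$ by $t_0$ we have $\mathrm{II}\ge ct_0^{-1/2}$. The neck has $\mathrm{II}=-1/2t_0$ at its inner end and $\mathrm{II}>0$ at its outer end. For large $t_0$ we attach it by Theorem \ref{thm:perelman} and rescale. The second claim follows from the first and Theorem \ref{thm:perelman}.
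\end{proof}

\subsection{Hopf structures}\label{sec:hopf}
For a Hermitian vector bundle $N$ of rank $2$ let $\nu=\mathfrak{su}(N)$ and let $q\colon N\to\nu$, $q(z)=i(2zz^*-|z|^2)$, be the Hopf map. We use the metric on $\nu$ with $|q(z)|=|z|^2$.

\begin{dfn}
A \emph{Hopf structure} on a compact connected manifold $B$ consists of
\begin{enumerate}
\item a non-empty neat submanifold $Z$ of codimension $3$, each component of which is labelled as a \emph{nut} or as a \emph{bolt},
\item a bundle $N\to Z$ as above and a tubular neighbourhood $D(\nu)\subset B$ of $Z$, called the \emph{tube},
\item a principal circle bundle over $B\setminus Z$ which on the tube is given by $q$.
\end{enumerate}
Its \emph{total space} $\hat B$ is the union of the circle bundle and $D(N)$, blown up along the zero section over the bolts.
\end{dfn}

\noindent The manifolds in Theorem \ref{thm:lift} are total spaces of Hopf structures on $Y/S^1$. Let $x\in H^2(B\setminus Z)$ be the Euler class. We orient the meridian $2$-spheres $m_i$ of the components of $Z$ so that $x(m_i)=1$.

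Conversely, given a tube, every class $x$ with $x(m_i)=1$ comes from a Hopf structure, unique up to isomorphism. Indeed, lifts of $\nu$ to $U(2)$ correspond to classes of fibre degree one in $H^2(S(\nu))$. Moreover $H^1(S(\nu))=H^1(Z)$, so every automorphism of the circle bundle over $S(\nu)$ is homotopic to one induced by an automorphism of $N$.

Suppose that $B$ is simply connected. By general position and the Gysin sequence, $\hat B$ is simply connected and
\begin{equation}\label{eq:split}
H_2(\hat B)=\ker\bigl(x\colon H_2(B\setminus Z)\to\bbZ\bigr)\oplus\bigoplus_{\text{bolts}}\bbZ e_j,
\end{equation}
where the $e_j$ are the exceptional spheres. Let $A$ be the group of formal sums $\sum n_im_i$ with $\sum n_i=0$. The pair $(B,B\setminus Z)$ gives an exact sequence
\begin{equation}\label{eq:seq}
H_3(B)\longrightarrow A\longrightarrow\ker x\longrightarrow H_2(B)\longrightarrow0.
\end{equation}
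We also recall that the Euler characteristic of $\hat B$ is that of the fixed point set.

\subsection{Surgery theory}
Let $G$ be a finitely generated abelian group and $\omega\colon G\to\bbZ/2$ a homomorphism. Let $\Omega(G,\omega)$ be the $6$-dimensional bordism group associated to the homotopy pullback of $BSO\xrightarrow{w_2}K(\bbZ/2,2)\xleftarrow{\omega}K(G,2)$. A closed, simply connected, oriented $6$-manifold $M$ with a homomorphism $H_2(M)\to G$ that pulls $\omega$ back to $w_2(M)$ defines a class $[M]\in\Omega(G,\omega)$.

\begin{thm}[{Zhubr \cite{Zhu}, Kreck \cite[Theorem D]{Kre}}]\label{thm:kreck}
Let $M$ and $M'$ be as above, and let both homomorphisms to $G$ be isomorphisms. If $[M]=[M']$ and $b_3(M)=b_3(M')$, then $M$ and $M'$ are diffeomorphic.
\end{thm}

\section{Lifting positive Ricci curvature}

\noindent In this section $B$ has dimension $d\ge3$. We put $\gamma=1/(10d)$ and $\beta=1-3\gamma$. Any smaller $\gamma>0$ works as well, and we use the same $\gamma$ whenever several bases occur.

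\subsection{The local models}
Let $(b,s_0)=(1,\frac12)$ for a nut and $(b,s_0)=(\frac54,1)$ for a bolt. On $\bbC^2\setminus0$ put $r=|z|^2$ and
\[s=r+s_0,\qquad a^2=s^2-\tfrac14,\qquad f^2=\frac{s^2-bs+\frac14}{s^2-\frac14}.\]
Let $g_S$ be the pullback of the unit round metric on $S^2$, and let $\theta$ be the standard connection form, normalized to have period $4\pi$ on the orbits. Then
\[f^{-2}dr^2+a^2g_S+f^2\theta^2\]
extends to a smooth $U(2)$-invariant Ricci flat metric. For a nut it is the Taub--NUT metric on $\bbC^2$ \cite{Haw}, and for a bolt it is the Taub-bolt metric on the blow-up of $\bbC^2$ \cite{Pag}. In both cases $r$, $r\theta$ and $f^2/r$ are smooth, and $f^2/r=1$ at $r=0$.

\begin{lem}\label{lem:model}
Let $g_Z^\lambda$ be a path of Euclidean metrics on $\bbR^{d-3}$, and assume that $\alpha=\frac12\partial_\lambda g_Z^\lambda|_{\lambda=0}$ satisfies $0\le\alpha\le g_Z^0$. Put $\varphi=s_0^\beta-s^\beta$. Let $L$ be the derivative at $\eta=0$ of the Ricci tensor of
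\[g_Z^{\eta\varphi}+e^{2\eta\varphi}(f^{-2}dr^2+a^2g_S)+f^2\theta^2.\]
Then $L\ge c\,s^{\beta-2}(\alpha\oplus1\oplus s^{-1})$ with respect to the orthogonal splitting into $\bbR^{d-3}$, $\ker\theta$ and the orbit direction.
\end{lem}

\begin{proof}
Let a dot denote $f\partial_r$, the derivative by arc length. Put
\[A=\dot a/a=fs/a^2,\quad F=\dot f/f,\quad p=-\dot\varphi=\beta s^{\beta-1}f,\quad\mu=1+\operatorname{tr}\alpha.\]
The formulas for the Ricci tensor of a cohomogeneity one metric show that $L$ is block diagonal with the following entries:
\begin{align*}
\bbR^{d-3}\colon&\quad\bigl(\dot p+(2A+F)p\bigr)\alpha,\\
\text{radial}\colon&\quad(\mu+1)\dot p+(2A-F)p,\\
\text{spherical}\colon&\quad\dot p+\bigl((2+\mu)A+F\bigr)p-|\varphi|f^2/a^4,\\
\text{orbit}\colon&\quad\mu Fp+|\varphi|f^2/a^4.
\end{align*}
We have $\partial_rf^2=(bs^2-s+b/4)/a^4\ge(s+\frac12)^{-2}$. Hence $Fp\ge cs^{\beta-3}$, which proves the estimate in the orbit direction. Next,
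\[\dot p=\bigl(F-(1-\beta)f/s\bigr)p\ge\bigl(F-(1-\beta)A\bigr)p.\]
From $|\varphi|\le s^{\beta-1}(s-\frac12)$ we get
\[\frac{|\varphi|f^2}{a^4}\le\frac{Ap}{\beta s(s+\frac12)}\le\frac2\beta Ap.\]
Since $1\le\mu\le d-2$ and $1-\beta\le3/(10d)\le1/10$, the first three entries are at least $\frac12(A+F)p$, with the factor $\alpha$ in the first case. This is at least $cs^{\beta-2}$, because $Ap\sim\beta s^{\beta-2}$ for large $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
Let $B$ carry a Hopf structure. Let $r$ be the norm on the tube, and let $\chi(r)$ be a cut-off function that equals $1$ for $r\le\frac14$ and $0$ for $r\ge\frac12$. A metric on $B$ is \emph{adapted} if along $Z$ it is the orthogonal sum $g_Z\oplus g_\nu$ of a metric on $Z$ and the bundle metric. Any metric becomes adapted after an isotopy of the tube. A \emph{datum} consists of
\begin{enumerate}
\item an adapted Ricci positive metric $g$;
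\item a smooth family of metrics $g^\lambda$ on the tube, for $\lambda$ near $0$, such that $g^0=g$, such that $g^\lambda=g_Z^\lambda\oplus e^{2\lambda}g_\nu$ along $Z$, and such that $\alpha=\frac12\partial_\lambda g_Z^\lambda|_{\lambda=0}$ satisfies $0<\alpha\le g_Z$;
\item a unitary connection on $N$, and a connection form $\theta$ of period $4\pi$ on the circle bundle which on the tube is the induced one;
\item a smooth function $w$ on $B$ such that
\[u=\chi\cdot(b/r-r^{-\gamma})+w\quad\text{satisfies}\quad\Delta u>0\text{ on }B\setminus Z.\]
\end{enumerate}
Unless stated otherwise we take $g^\lambda=e^{2\lambda}g$.

\begin{lem}\label{lem:data}
If $B$ is closed, then every adapted Ricci positive metric is part of a datum. Two data are joined by a path if their metrics are joined by a path of adapted Ricci positive metrics.
\end{lem}

\begin{proof}
As $g$ is adapted, $\Delta(1/r)=O(r^{-2})$ and $\Delta(-r^{-\gamma})\sim\gamma(1-\gamma)r^{-2-\gamma}$. So for every $w$ the function $\Delta u$ is integrable and tends to $+\infty$ at $Z$. In particular, (iv) is an open condition. The divergence theorem gives $\int_B\Delta u=4\pi\int_Zb>0$. Starting with $w=0$, we can therefore find $k\in C_c^\infty(B\setminus Z)$ with $\int k=0$ and $\Delta u+k>0$, and we solve $\Delta w=k$. The second claim holds because the conditions (ii)--(iv) are convex for fixed $g$.
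\end{proof}

\noindent Extend $g_S$ over the tube by means of the connection. For $\eps>0$ put $\rho=r+\eps s_0$, $f_\eps=f(r/\eps)$ and $a_\eps=\eps a(r/\eps)$, and define
\begin{gather*}
Q=\chi\cdot\bigl((f_\eps^{-2}-1)dr^2+(a_\eps^2-r^2)g_S\bigr),\qquad\varphi=\eps^\gamma\chi\cdot\bigl((\eps s_0)^\beta-\rho^\beta\bigr),\\
V=1+\chi\cdot(f_\eps^{-2}-1-\eps\rho^{-\gamma})+\eps w.
\end{gather*}
Our metric on $\hat B$ is
\begin{equation}\label{eq:ansatz}
g_\eps=g^\varphi+e^{2\varphi}Q+\eps^2V^{-1}\theta^2.
\end{equation}
To see that it is smooth, we write it near $r=0$ as
\[\bigl(g^\varphi-e^{2\varphi}(dr^2+r^2g_S)\bigr)+e^{2\varphi}(f_\eps^{-2}dr^2+a_\eps^2g_S+\eps^2f_\eps^2\theta^2)+\eps^2(V^{-1}-e^{2\varphi}f_\eps^2)\theta^2.\]
The first term is smooth and equals $g_Z$ at $r=0$. The second is a smooth multiple of the rescaled model metric on the fibres. The third is a smooth multiple of $(r\theta)^2$.

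Theorem \ref{thm:lift} follows from Lemma \ref{lem:data} and the next proposition, in which $B$ may have boundary.

\begin{prop}\label{prop:estimate}
The metric $g_\eps$ has positive Ricci curvature for all sufficiently small $\eps$, uniformly for compact families of data.
\end{prop}

\begin{proof}
We use the index $h$ for $\ker\theta$ and $v$ for the unit vector along the orbits. Locally away from $Z$ we write $\theta=d\psi+\vartheta$ with a form $\vartheta$ on the base. Recall that $\Ric_{vv}=\frac12\Delta_{g_\eps}\log V+\frac14\eps^2V^{-1}|d\theta|^2$.

Fix $r_*>0$. On $\{r\ge r_*\}$, which is meant to include the complement of the tube, we use the fibre coordinate $y=\eps\psi$. There $\varphi\to0$, $Q=O(\eps)$ and $(V-1)/\eps\to u$, all in $C^\infty$. Hence
\begin{equation}\label{eq:bulk}
\Ric_{hh}=\Ric(g)+o(1),\quad\Ric_{vv}=\eps\bigl(\tfrac12\Delta u+o(1)\bigr),\quad\Ric_{hv}=O(\eps),
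\end{equation}
which is positive definite for small $\eps$. It remains to treat $\{r\le r_*\}$ for some $r_*$ that is independent of $\eps$.

Fix a point in this region and put
\[\ell=\max(r,\eps),\qquad\sigma=\eps/\ell,\qquad\kappa=\ell^{1-\gamma},\qquad\eta=\eps^\gamma\ell^\beta,\qquad\xi=\sigma^\beta.\]
Choose coordinates on $Z$ centred at the foot point, and trivialize $N$. Dilate the coordinates on $Z$ and $\nu$ by $\ell^{-1}$ and multiply the metric by $\ell^{-2}$. In the new coordinates
\[\varphi=\eta\bigl(\xi s_0^\beta-(r+\sigma s_0)^\beta\bigr),\qquad V=f(r/\sigma)^{-2}-\sigma\kappa(r+\sigma s_0)^{-\gamma}+\sigma\ell w.\]
If $\sigma=1$, our point lies in the compact part $\{r\le1\}$ of the model, and we use smooth charts of the model. If $\sigma<1$, it lies at $r=1$ and we use the fibre coordinate $y=\sigma\psi$. The functions $f(r/\sigma)$ and $\sigma a(r/\sigma)$ are smooth in $\sigma\in[0,1]$ near $r=1$. In both cases the rescaled metric near the point is thus a smooth function of the parameters $\sigma,\xi\in[0,1]$ and $\ell,\kappa,\eta$ near $0$, regarded as independent variables ($\sigma=\xi=1$ being fixed in the first case). The same is true of its Ricci tensor $R$, uniformly in the chosen point. We know the following about $R$.
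\begin{enumerate}[label=(\alph*)]
\item For $\ell=\kappa=0$, the metric is invariant under $U(2)$, complex conjugation and $-1$ on $\bbR^{d-3}$, so $R_{hv}=0$. If also $\eta=0$, then $R=0$. For $\xi=\sigma^\beta$ it is a rescaling of the metric in Lemma \ref{lem:model}, so $L=\partial_\eta R|_{\eta=0}$ satisfies $L\ge c(\alpha\oplus1\oplus\sigma)$.
\item For $\sigma=0$, the metric is a Riemannian product with $dy^2$. Hence $R_{vv}/\sigma$ and $R_{hv}/\sigma$ are smooth. At $\sigma=\eta=0$ and $\kappa=\ell^{1-\gamma}$ we have $R_{hh}=\ell^2\Ric(g)$ and $R_{vv}/\sigma=\frac12\ell^3\Delta u$.
\end{enumerate}
Put $\delta=\sigma\kappa+\eta\kappa+\eta^2$. Since $\ell\le\kappa$, Taylor's formula gives
\begin{equation}\label{eq:inner}
\begin{aligned}
R_{hh}&=\ell^2\Ric(g)+\eta L_{hh}+O(\delta),\\
R_{vv}&=\tfrac12\sigma\ell^3\Delta u+\eta L_{vv}+O(\sigma\delta),\\
R_{hv}&=O(\sigma\kappa).
\end{aligned}
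\end{equation}
For $\sigma=1$ only (a) is needed, and we read this as $R=\eta L+O(\delta)$. The terms involving $\Ric(g)$ and $\Delta u$ are non-negative. Furthermore
\[\sigma\kappa=\eps^\gamma\sigma^{1-2\gamma}\eta\le\eps^\gamma\sqrt\sigma\,\eta.\]
As a quadratic form, the error in \eqref{eq:inner} is therefore bounded by a constant times $(\eps^\gamma+\kappa+\eta)\,\eta\,(1\oplus1\oplus\sigma)$. This is dominated by $\eta L$ if $r_*$ and $\eps$ are small.
\end{proof}

\noindent For closed $B$ we thus obtain a path component $\frg(g)$ of $\calR(\hat B)$, containing $g_\eps$ for small $\eps$. It depends only on the path component of $g$ among adapted Ricci positive metrics. As the construction is natural, we get the following.

\begin{lem}\label{lem:natural}
Let an automorphism of the Hopf structure cover the diffeomorphism $\psi$ of $B$. If $\psi^*g$ is joined to $g$ through adapted Ricci positive metrics, then the induced diffeomorphism of $\hat B$ preserves $\frg(g)$.\qed
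\end{lem}

\subsection{Convex fillings}

\begin{prop}\label{prop:filling}
Let $B$ carry a Hopf structure such that $D=\partial B$ is connected and meets $Z$. Let $g_D$ be an adapted Ricci positive metric on $D$. If $B$ is a convex filling of the component of $g_D$, then $\hat B$ is a convex filling of $\frg(g_D)$.
\end{prop}

\begin{proof}
Fix a datum on $D$ with function $w_D$. Choose $k\colon[0,\infty)\to(0,1]$ that is $C^2$-close to $1$, with $k''<0$ on $[0,1)$ and $k=1$ on $[1,\infty)$. By Lemma \ref{lem:glue} and Theorem \ref{thm:perelman} we can attach $([0,\infty)\times D,dt^2+k^2g_D)$ to $B$. The result is Ricci positive outside the cylinder $\{t\ge1\}$. Extend the Hopf structure and the connections as products. Then make the tube adapted by an isotopy, which on $\{t\ge\frac12\}$ is the rescaling by $k(t)$.

Extend $w_D$ to a function $w$ that is independent of $t$ on the cylinder. Then $\Delta u\ge c$ on the cylinder, and the integral of $\Delta u$ over the compact part $\{t\le2\}$ is positive. As in Lemma \ref{lem:data}, there is a smooth function $j$ supported in this part with $\int j=0$ and $\Delta u+j>0$. Minimizing $\int\frac12|dw'|^2+jw'$ yields a solution of $\Delta w'=j$ of finite energy. By elliptic estimates, $w'$ is arbitrarily $C^2$-close to a constant on $[T-2,T-1]\times D$ if $T$ is large. We subtract this constant, cut off $w'$ on that slab, and add the result to $w$. Now $\Delta u>0$ everywhere, and $w=w_D$ for $t\ge T-1$.

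Next replace $k$ by $k-\tau\,\phi(t)(t-T)^2$, where $\phi=0$ for $t\le\frac12$ and $\phi=1$ for $t\ge\frac34$, and rescale the tube accordingly. For small $\tau>0$ the metric on $\{t\le T\}\cong B$ is Ricci positive and $\Delta u>0$ persists. We obtain a datum which near $t=T$ is symmetric under reflection in $t$ and which restricts to the given datum on $D$. For small $\eps$ the metric $g_\eps$ on $\hat B$ is therefore Ricci positive, with totally geodesic boundary and with boundary metric in $\frg(g_D)$. A small conformal change that is trivial on the boundary achieves $\mathrm{II}>0$.
\end{proof}

\subsection{Exchanging two circles}
Consider two Hopf structures on the round sphere $(S^3,g)$, with finite sets $Z_1,Z_2$ and disjoint tubes. Choose data for both, such that $\theta_1$ is flat on the tube of $Z_2$ and vice versa. Let $(D_i,g_i)$ be the total spaces with the metrics \eqref{eq:ansatz} for parameters $\eps_i$, and let
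\[Y=D_1\times_{S^3}D_2.\]
Then $Y$ is the total space of the first structure pulled back to $D_2$, and of the second structure pulled back to $D_1$. The flat connections identify the new tubes with products of the old ones with $S^1$, and the metrics $g_i$ are adapted.

\begin{prop}\label{prop:exchange}
For small $\eps_1$ and $\eps_2$, the components $\frg(g_1)$ and $\frg(g_2)$ of $\calR(Y)$ are equal.
\end{prop}

\begin{proof}
We mark the ingredients of \eqref{eq:ansatz} with indices and put
\[g(\eps_1,\eps_2)=e^{2\varphi_1+2\varphi_2}(g+Q_1+Q_2)+\frac{\eps_1^2\theta_1^2}{V_1-2\eps_1\varphi_2}+\frac{\eps_2^2\theta_2^2}{V_2-2\eps_2\varphi_1}.\]
This is of the form \eqref{eq:ansatz} over $(D_2,g_2)$, with $\eps=\eps_1$, $w=w_1-2\varphi_2$ and
\begin{equation}\label{eq:family}
g^\lambda=e^{2\lambda}g+(1+\eps_2w_2-2\eps_2\lambda)^{-1}dy_2^2,\qquad dy_2=\eps_2\theta_2.
\end{equation}
We claim that it is Ricci positive for all $(\eps_1,\eps_2)\in(0,\eps_0]^2$ if $\eps_0$ is small. Let $v_i$ be the unit vector along the $i$-th circle.

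Near $Z_1$, we regard \eqref{eq:family} as a smooth family in $\eps_2\in[0,\eps_0]$ on a ball times $\bbR$. Then \eqref{eq:inner} holds uniformly in $\eps_2$, with $\alpha=\eps_2/(1+\eps_2w_2)$ on unit vectors. We have $\Ric(g_2)\ge0$, and $\Delta u>0$ on a neighbourhood of $Z_1$ that is independent of $\eps_2$. The reflection in $y_2$ is a local isometry, so $v_2$ is an eigenvector of the Ricci tensor. On its orthogonal complement, the argument following \eqref{eq:inner} applies unchanged. For $\eps_2=0$ the metric is a product with $dy_2^2$, so $R_{v_2v_2}/\eps_2$ is smooth in all parameters. Applying Taylor's formula to this quotient gives
\begin{equation}\label{eq:second}
R_{v_2v_2}=\ell^2\Ric(g_2)(v_2,v_2)+\eta L_{v_2v_2}+O(\eps_2\delta)\ge c\,\eps_2\eta.
\end{equation}
This proves the claim on a fixed neighbourhood of $Z_1$, and by symmetry on one of $Z_2$.

On the complement of these neighbourhoods we have, as in \eqref{eq:bulk},
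\begin{gather*}
\Ric_{hh}=\Ric(g)+o(1),\qquad\Ric_{v_iv_i}=\eps_i\bigl(\tfrac12\Delta u_i+o(1)\bigr),\\
\Ric_{hv_i}=O(\eps_i),\qquad\Ric_{v_1v_2}=O(\eps_1\eps_2).
\end{gather*}
This is positive definite for small $\eps_0$, which proves the claim.

Now fix $\eps_2$ and let $\eps_1\to0$. Away from the preimage of $Z_1$, the function $\Ric_{v_1v_1}/\eps_1$ converges to $\frac12\Delta_{g_2}(u_1-2\varphi_2)$. This limit is positive near $Z_2$ by \eqref{eq:second} with the indices exchanged. It is positive on the complement of the two neighbourhoods by the last display, and near $Z_1$ as noted above. So we have described a datum on $D_2$, and $g(\eps_1,\eps_2)\in\frg(g_2)$ for small $\eps_1$. By the claim this holds for all $\eps_1\le\eps_0$. By symmetry $g(\eps_1,\eps_2)\in\frg(g_1)$.
\end{proof}

\subsection{Conjugating a bolt}
The next lemma is only needed for manifolds that are not spin. Consider a Hopf structure on $S^3$ with small round tubes and total space $D$. Assume that the north pole is a bolt with exceptional class $e_+$, and that all other points of $Z$ lie within distance $\frac14$ of the south pole. Let $U\subset D$ be the preimage of a small neighbourhood of the closed northern hemisphere. It is the blow-up of a ball in $\bbC^2$.

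\begin{lem}\label{lem:conj}
For a suitable datum and small $\eps$, there is a diffeomorphism $\iota$ of $D$ supported in $U$ with $\iota_*e_+=-e_+$, such that $\iota^*g_\eps$ and $g_\eps$ are joined by a path in $\calR(D)$ that is constant outside $U$.
\end{lem}

\begin{proof}
Take $\theta$ to be $U(2)$-invariant on $U$. Around each point of $Z$ choose a radial function that equals $b/r-r^{-\gamma}$ near the point up to a constant, has positive Laplacian on the open punctured ball of radius $1$, and vanishes outside. This amounts to choosing its radial flux to be increasing. Add to the sum of these functions a small multiple of a smooth even function of the latitude whose Laplacian is positive outside the polar caps of radius $\frac12$. We take the result as $u$.

On $U$, the metric $g_\eps$ is invariant under $U(2)$ and under complex conjugation. The preimage of the equator is a totally geodesic Berger sphere $(S^3,h)$ of positive Ricci curvature. Let $t$ be the signed distance from it. The metric $g'=dt^2+\cos^2(t)h$ is Ricci positive near $t=0$ and has the same $1$-jet there as $g_\eps$. Let $\phi(t)\in[0,1]$ equal $1$ near $0$, with small support and with $|t\phi'|+|t^2\phi''|$ small. The Ricci tensor of $g_\eps+\tau\phi\cdot(g'-g_\eps)$, for $\tau\in[0,1]$, is close to a convex combination of those of $g_\eps$ and $g'$. So we may assume that the metric equals $g'$ on a short collar.

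Now we stretch this collar and deform $\cos t$ through even functions with negative second derivative, keeping the germs at the ends. Their slopes stay small, so the Ricci curvature stays positive. In this way we arrange that the collar contains a piece $dt^2+t\,h$, $t\in[t_0,t_0e^{1/\tau}]$, with $\tau$ as small and $t_0$ as large as we wish. Call the resulting metric $g''$.

Complex conjugation on $S^3$ lies in $SO(4)$. Join it to the identity by a path $R_s$ in $SO(4)$. Let $\iota$ be complex conjugation to the north of this piece, $R_{\tau\log(t/t_0)}$ on it, and the identity to the south. On the piece,
\[\iota^*g''=dt^2+t\,(R_s^*h)(dz+\lambda W_s\,ds,\;dz+\lambda W_s\,ds),\qquad s=\tau\log(t/t_0),\]
where $\lambda=1$ and the vector fields $W_s$ generate rotations. Elsewhere $\iota^*g''=g''$. We let $\lambda$ decrease to $0$. After rotating the slices, each of these metrics has the form of Lemma \ref{lem:neck}, so it is Ricci positive. It remains to contract the loop $R_s^*h$ in $\calR(S^3)$ and to apply Lemma \ref{lem:neck} to the contraction. This is possible because $h$ is joined to the round metric through Ricci positive Berger metrics, all of which are invariant under conjugation.
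\end{proof}

\section{Prescribing characteristic numbers}

\noindent Let $M$ be a closed, simply connected, oriented $6$-manifold. Put $G=H_2(M)$, let $\omega\colon G\to\bbZ/2$ be given by $w_2(M)$, and let $G_0=\ker\omega$.

\subsection{Generators of the bordism group}
Let $P$ be the blow-up of $\cp3$ along a line. For $h\in G_0$, let $[\cp3,h]\in\Omega(G,\omega)$ be the class obtained by sending a line to $h$. If in addition $e\in G\setminus G_0$, let $[P,h,e]$ be the class obtained by sending a general line to $h$ and the exceptional sphere to $e$.

\begin{lem}\label{lem:generators}
The class of every simply connected manifold in $\Omega(G,\omega)$ is an integral linear combination of the classes $[\cp3,h]$ and $[P,h,e]$.
\end{lem}

\begin{proof}
Let $M'$ be such a manifold. By the Hurewicz theorem and the Whitney trick, generators of the torsion of $H_3(M')$ are represented by disjoint embedded $3$-spheres. Their normal bundles are trivial. The group $H^3$ of their complement is $H^3(M')/\text{torsion}$, so the complement has free $H_2$. So does the result of surgery on these spheres, which is bordant to $M'$. By naturality we may thus assume that $G$ is free.

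Then $\Omega(G,\omega)$ is $\Omega_6^{\mathrm{Spin}}(BT^n)$ if $\omega=0$ and $\Omega_6^{\mathrm{Spin}^c}(BT^n)$ otherwise. Both groups are torsion free by the Atiyah--Hirzebruch spectral sequence. In the first case the only possible torsion comes from $H_4(BT^n;\bbZ/2)$, which does not survive because $Sq^2$ is exact on $H^*(BT^n;\bbZ/2)$ in positive degrees. In the second case the coefficients up to degree $6$ are free and lie in even degrees. A class is therefore determined by its rational characteristic numbers, and hence by the function
\[I(z)=\tfrac1{48}\langle z^3-p_1z,[M']\rangle\]
on the set of lifts $z\in\Hom(G,\bbZ)$ of $\omega$. This is an odd polynomial of degree at most $3$. It takes integer values, since it is the index of a $\mathrm{Spin}^c$ Dirac operator.

We identify $h\in G_0$ with the function $z(h)/2$, and $e\notin G_0$ with the function $z(e)$. Put
\[T(h)=\frac{h^3-h}6,\qquad S(e)=\frac{e^3-e}{24},\qquad C(e)=\frac{e^2-1}8.\]
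For $[\cp3,h]$ we get $I=T(h)$. On $P$ we have $z^3=8h^3-6he^2+2e^3$ and $p_1z=2h+2e$, so $[P,h,e]$ gives $I=T(h)-hC(e)+S(e)$. The group $\Pi$ generated by these functions contains $T(h)$, $S(e)$ and $hC(e)$. Taking differences of $T$, we see that it contains $hh'(h+h')/2$ and $hh'h''$, and hence $h=h^3-6T(h)$. We show that it contains every odd integer-valued polynomial $I$ of degree at most $3$.

If $\omega\ne0$, choose a basis $e,y_1,\dots,y_n$ of $G$ with $y_i\in G_0$. The function $e$ lies in $\Pi$, since it corresponds to the element $2e\in G_0$. Evaluating at $e=1$ and $e=3$ shows that $I(e,0)$ is an integral combination of $S(e)$ and $e$, which we subtract. Third differences show that the coefficient of $e^2y_i$ lies in $\frac18\bbZ$, and that of $ey_iy_j$ lies in $\frac12\bbZ$ for $i\neq j$. The coefficient of $ey_i^2$ also lies in $\frac12\bbZ$, because $I(1,y)+I(1,-y)$ is an integer. Subtracting multiples of $y_iC(e)$ and of
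\[y_iC(e+2y_j)-y_iC(e)=y_iy_j(e+y_j)/2,\]
we are left with a polynomial in the $y_i$ alone. If $\omega=0$, this is the situation from the start.

The coefficient of $y_i^3$ lies in $\frac16\bbZ$ and is removed using $T(y_i)$. Then the coefficients of $y_i$, and of $y_iy_jy_l$ with distinct indices, are integers, so we remove these terms too. Finally, the coefficients of $y_i^2y_j$ and $y_iy_j^2$ lie in $\frac12\bbZ$ and have integral sum. These terms are combinations of $y_iy_j(y_i+y_j)/2$ and $y_i^2y_j$.
\end{proof}

\subsection{The gluing diffeomorphisms}
Choose a presentation
\begin{equation}\label{eq:presentation}
0\longrightarrow\bbZ^k\longrightarrow\bbZ^n\longrightarrow G_0\longrightarrow0,\qquad1\le k\le n,\quad n\ge2.
\end{equation}
A Hopf structure on $S^3$ is given by a finite set of labelled points with signs that add up to zero. Let $Z_1$ consist of $n$ pairs of nuts of opposite signs. Let $Z_2$ consist of two pairs of points of opposite signs. If $\omega=0$, both are pairs of nuts. If $\omega\ne0$, one is a pair of nuts and the other a pair of bolts. In the latter case we put one bolt at the north pole and all other points of $Z_1\cup Z_2$ near the south pole, and we use the datum of Lemma \ref{lem:conj} for $Z_2$.

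Let $Y=D_1\times_{S^3}D_2$, let $\frg$ be the component from Proposition \ref{prop:exchange}, and let $\Gamma$ be the group of orientation preserving diffeomorphisms of $Y$ that preserve $\frg$.

Applying \eqref{eq:split} to $Y\to D_1$, we write $H:=H_2(Y)=H_0\oplus E$. Here $E=0$ if $\omega=0$, and $E=\bbZ e_+\oplus\bbZ e_-$ otherwise. The class $w_2(Y)$ is non-zero on $e_\pm$. It vanishes on $H_0$, which is carried by a principal $T^2$-bundle over an open subset of $S^3$. Let $A_i$ be the group $A$ for $Z_i$, and let $\zeta_i\in A_i$ be the signed sum of all meridians. Then \eqref{eq:seq} gives $H_2(D_1)=A_1/\zeta_1$ and $H_2(D_2)=A_2/\zeta_2\oplus E$, as well as exact sequences
\[0\to A_1\to H\to H_2(D_2)\to0,\qquad0\to A_2\to H_0\to H_2(D_1)\to0.\]
The compositions $A_i\to H\to H_2(D_i)$ are the quotient maps. It follows that $H_0=A_1+A_2$, and that $A_1\cap A_2$ is generated by $\zeta:=\zeta_1=\pm\zeta_2$. Hence
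\[H_0/\zeta=A_1/\zeta\oplus A_2/\zeta\cong\bbZ^{2n-2}\oplus\bbZ^2.\]

\begin{lem}\label{lem:linear}
Every automorphism in $\Hom(E,H_0/\zeta)\rtimes SL(H_0/\zeta)$ of $H/\zeta$ is induced by an element of $\Gamma$ that fixes $\zeta$. If $\omega\ne0$, there is also an element $\iota\in\Gamma$ that fixes $H_0$ and $e_-$ and sends $e_+$ to $-e_+$.
\end{lem}

\begin{proof}
Let $Y\to D$ be either of the two projections. The submanifold $Z\subset D$ is a union of circles $C_i$, with meridians $m_i$. Let $a_i\in H_2(D)=\pi_2(D)$ be classes with $\sum a_i=0$. By general position in the $4$-manifold $D$, there is a loop of embeddings of $Z$ during which $C_i$ sweeps out $a_i$. Extend it to an ambient isotopy $\psi_t$ such that all $\psi_t^*g$ are adapted, where $g$ is the metric of $D$, and such that $\psi_1$ acts on the tube by a bundle isometry. Counting the intersections of a $2$-cycle with the moving circles shows that, up to a universal sign, $\psi_1$ acts on $H_2(D\setminus Z)$ by
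\begin{equation}\label{eq:transvection}
y\longmapsto y+\sum_i(y\cdot a_i)m_i.
\end{equation}
Since $\sum a_i=0$, it preserves the Euler class. So $\psi_1$ lifts to $Y$, and the lift lies in $\Gamma$ by Lemma \ref{lem:natural}.

The intersection form of $D$ is unimodular. For $D=D_2$, we can therefore add to the identity of $H$ any homomorphism $H/A_1\to A_1$. For $D=D_1$, we can add to the identity of $H_0$ any homomorphism $H_0/A_2\to A_2$, while fixing $E$. Modulo $\zeta$, these maps include all elementary matrices in the two off-diagonal blocks of $A_1/\zeta\oplus A_2/\zeta$, and those generate $SL(H_0/\zeta)$. They also include $\Hom(E,A_1/\zeta)$, whose conjugates generate $\Hom(E,H_0/\zeta)$.

For the last claim, note that $Y\to D_2$ is a trivial circle bundle over the set $U$ of Lemma \ref{lem:conj}. So the diffeomorphism $\iota$ of that lemma lifts as a product, and the lift lies in $\Gamma$ by Lemma \ref{lem:natural}. It fixes $H_0$ and $e_-$, because these classes are carried by the complement of $U\times S^1$.
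\end{proof}

\subsection{Prescribing the homology}

\begin{lem}\label{lem:homology}
There are convex fillings $X,X'$ of $\frg$ and an element $\phi\in\Gamma$ such that $M_0=X\cup_\phi X'$ is simply connected, $b_3(M_0)=b_3(M)$, and $(H_2(M_0),w_2)\cong(G,\omega)$. The map $H\to G$ induced by $\partial X\subset M_0$ kills $\zeta$ and maps $H_0$ onto $G_0$.
\end{lem}

\begin{proof}
Join the two points in each pair of $Z_2$ by an arc in $D^4$. The Hopf structure extends over $D^4$, and we let $B$ be its total space. A small spherical cap is a convex filling of the round metric. So by Proposition \ref{prop:filling}, $B$ is a convex filling of the component of $g_2$.

By \eqref{eq:split} and \eqref{eq:seq}, $H_2(B)$ is free of rank $1$ if $\omega=0$ and of rank $2$ otherwise, and $H_2(D_2)\to H_2(B)$ is onto. The kernel is the sum of a rank one summand of $A_2/\zeta$ and, if $\omega\ne0$, of $\bbZ(e_+-e_-)$, for a suitable orientation of $e_-$. Duality shows that $H_4(B)=0$ and that $H_3(B)$ is free. The Euler characteristic of $B$ is $2$ or $3$ respectively, so $H_3(B)=0$.

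The preimage of $Z_1$ in $D_2=\partial B$ consists of $2n$ oriented circles. Let $\Sigma\subset B$ be an embedded oriented surface bounded by them, with $m$ components, none of them closed, and of total genus $p$. By general position we can prescribe $p$ and the distribution of the circles among the components. The Euler class of $Y\to D_2$ is dual to a surface in $D_2$ with the same boundary. After taking the connected sum of $\Sigma$ with an embedded sphere, the two surfaces are homologous in $B$ relative to the circles. Then the Euler class extends over $B\setminus\Sigma$, and hence the Hopf structure extends over $B$. Its total space $X_\Sigma$ is a convex filling of $\frg$ by Proposition \ref{prop:filling}. It is simply connected and has Euler characteristic $2m-2n-2p$.

Comparing \eqref{eq:seq} for $Y$ and $X_\Sigma$ shows that $H\to H_2(X_\Sigma)$ is a surjection onto a free group. Its kernel meets $H_0$ in a direct summand of rank $2n-m+1$. If $\omega\ne0$, the projection of the kernel to $E$ is $\bbZ(e_+-e_-)$.

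For $X$ we let $\Sigma$ consist of $n$ annuli, one for each pair in $Z_1$. Call the kernel $K$, and put $K_0=K\cap H_0$. Then $\zeta\in K_0$, and both $K_0/\zeta$ and $F=H_0/K_0$ are free of rank $n$. For $X'$ we take $m=2n+1-k$ and $2p=b_3(M)$, which is possible since $b_3(M)$ is even. Call the kernel $K'$, and put $K_0'=K'\cap H_0$. Then $K_0'$ has rank $k$. Since $m>n$, some component of $\Sigma$ has only one boundary circle, so $\zeta$ is primitive in $H_2(X')$. Hence $K_0'$ embeds in $H_0/\zeta$ as a direct summand.

Identify \eqref{eq:presentation} with a sequence $0\to K_0'\to F\to G_0\to0$. As $k\le n$, the first map lifts to a split injection $K_0'\to H_0/\zeta\cong F\oplus K_0/\zeta$. This differs from the given embedding by an element of $SL(H_0/\zeta)$. If $\omega=0$, let $\phi\in\Gamma$ induce this element. Then $H_2(M_0)=H/(K+\phi K')\cong G$.

If $\omega\ne0$, then $H/K=F\oplus\bbZ e_+$, and $\iota K'$ is spanned by $K_0'$ and an element of $e_++e_-+H_0$. Choose $e\in G\setminus G_0$, and a lift $v\in F$ of $2e\in G_0$. Let $\phi=\phi'\iota$, where $\phi'\in\Gamma$ induces the above element of $SL(H_0/\zeta)$. By Lemma \ref{lem:linear} we can choose the component of $\phi'$ in $\Hom(E,H_0/\zeta)$ so that the additional generator is mapped to $2e_+-v\in H/K$. Then again $H/(K+\phi K')\cong G$, and $w_2$ corresponds to $\omega$.

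In both cases $b_2(M_0)=n-k$, and the Euler characteristic of $M_0$ is $2+2(n-k)-2p$. Therefore $b_3(M_0)=2p=b_3(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It remains to adjust the bordism class.

\begin{lem}\label{lem:twist}
Let $M_0=X\cup_\phi X'$ be as in Lemma \ref{lem:homology}, and let $\Theta$ be one of the classes $\pm[\cp3,h]$ or $\pm[P,h,e]$. There is an element $\lambda\in\Gamma$ that acts trivially on $H$ and satisfies
\[[X\cup_{\lambda\phi}X']=[M_0]+\Theta\in\Omega(G,\omega).\]
\end{lem}

\begin{proof}
We use the projection $Y\to D_1$. Among the four circles in $D_1$ choose a nut $C_1$ and a second circle $C_2$. The latter is a nut in the case of $\cp3$, and it is the bolt with exceptional class $e_+$ in the case of $P$. Let a small arc of $C_1$ sweep once around a meridian sphere of $C_2$. As in the proof of Lemma \ref{lem:linear}, this loop of embeddings yields an element $\lambda_0\in\Gamma$. It acts trivially on $H$ by \eqref{eq:transvection}, since the meridian is null-homologous in $D_1$.

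Consider a collar $Y\times[0,1]\subset M_0$ as a total space over $D_1\times[0,1]$. Regluing by $\lambda_0$ amounts to replacing $C_1\times[0,1]$ by its connected sum with the meridian of $C_2\times[0,1]$. This change takes place in a $5$-ball that meets the two annuli in standard discs. Let $W$ and $W'$ be the total spaces over this ball before and after the change. The usual cut-and-paste bordism gives
\[[X\cup_{\lambda_0\phi}X']=[M_0]+[W'\cup-W].\]
The manifold $W'\cup-W$ is the total space of a Hopf structure on $S^5$ for which $Z$ consists of an unknotted $2$-sphere and its meridian. These are the two factors of the join $S^5=S^2*S^2$, which is the orbit space of the circle action on $\cp3$ with weights $(1,1,0,0)$. Hence $W'\cup-W$ is $\cp3$ or $P$ respectively. Up to sign, the line corresponds to $m_1-m_2\in A_2$ and the exceptional sphere to $e_+$.

The class $m_1-m_2$ is primitive in $H_0/\zeta\cong F\oplus K_0/\zeta$, and every element of $G_0$ is the image of a primitive vector. By Lemma \ref{lem:linear}, there is thus a $\psi\in\Gamma$ such that the composition of $\psi_*$ with $H\to G$ sends the line to $h$ and, in the case of $P$, the exceptional sphere to $e$. One of the two elements $\lambda=\psi\lambda_0^{\pm1}\psi^{-1}$ has the required effect.
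\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_0=X\cup_\phi X'$ be given by Lemma \ref{lem:homology}. By Lemma \ref{lem:generators}, the difference $[M]-[M_0]$ is a finite sum of classes $\pm[\cp3,h]$ and $\pm[P,h,e]$. Regluing by an element of $\Gamma$ that acts trivially on $H$ preserves all properties listed in Lemma \ref{lem:homology}. So we can apply Lemma \ref{lem:twist} once for each summand. We obtain $\lambda\in\Gamma$ such that $X\cup_{\lambda\phi}X'$ has second homology $G$, the same third Betti number as $M$, and the same class in $\Omega(G,\omega)$. By Theorem \ref{thm:kreck} it is diffeomorphic to $M$. Since $\lambda\phi$ preserves $\frg$, it is a union of two convex fillings of $\frg$. It admits a metric of positive Ricci curvature by Lemma \ref{lem:glue}.
\end{proof}

\end{document}
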